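# The sharp stable range for the cohomology of the space of smooth plane curves

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $P_d$ be the space of nonsingular complex ternary forms of degree $d$, and let $M_d=P_d/GL_3$. Cohomology has rational coefficients. For $d\ge3$, Peters and Steenbrink [PS] proved that
$$H^*(P_d)\cong H^*(GL_3)\otimes H^*(M_d).\tag{1}$$

Vassiliev [Va] computed $H^*(P_d)$ for $d\le4$; in particular $H^6(M_4)\neq0$. Gorinov [Go] proved that $P_5$ has Poincaré polynomial $(1+t)(1+t^3)(1+t^5)$, which is that of $GL_3$.

For general $d$, the best result I know is Tommasi's [To]: $H^i(M_d)=0$ for $0<i<(d+1)/2$. She remarks that this improves if one discards collinear configurations; for plane curves that remark gives a range of about $d$. Aumonier [Au] and Das–Howe [DH] extended stability to other ambient varieties. To my knowledge, the optimal range was not known, and no unstable class had been identified for $d>4$.

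**Theorem A.** For every $d\ge4$, $H^i(M_d)=0$ for $0<i<3d/2$.

This is sharp for $d=4$. For large $d$ we find the true range.

**Theorem B.** There is an absolute constant $d_0$ such that the following holds for $d\ge d_0$. Put $m=2\lfloor 3d/4\rfloor$. Put $\varepsilon=1$ if $d\equiv1\pmod 4$, and $\varepsilon=0$ otherwise.

1. $H^i(M_d)=0$ for $0<i<6d-18$. Equivalently, the Poincaré polynomial of $P_d$ is congruent to $(1+t)(1+t^3)(1+t^5)$ modulo $t^{6d-18}$.
2. The Hodge type $\tau=(3d-9+\varepsilon,\ 3d-8+m+\varepsilon)$ occurs in $H^i(P_d)$ exactly when $i=6d-18+\varepsilon$. Its multiplicity is the dimension of the space of cusp forms of weight $m+2$ for $SL_2(\mathbb Z)$, plus the corresponding dimension for $\Gamma_0(2)$ if $d\equiv2\pmod4$.

Thus the first unstable group has degree exactly $6d-18$ if $d\not\equiv1\pmod 4$, and degree $6d-18$ or $6d-17$ otherwise. I have not computed a value of $d_0$.

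**Corollary C.** For $d\ge d_0$, the number of smooth plane curves of degree $d$ over $\mathbb F_q$ is not a polynomial in $q$, even if finitely many characteristics are excluded.

*Proof.* By Katz [Ka], a polynomial count forces the Hodge–Deligne polynomial $E(P_d;x,y)$ to be a polynomial in $xy$. This contradicts Theorem B(2). ∎

The proofs dualize the columns of a Vassiliev-type spectral sequence. The dual of a column parametrizes linear dependencies among singularity conditions, and each dependency lies on a canonical curve of low degree. Lines and conics contribute nothing. Curves of degree at least four contribute only in degrees $\ge 8d-O(1)$. Cubics produce the first unstable classes.

## 2. A spectral sequence and its dual

Let $V_t$ be the space of ternary forms of degree $t$. Put $N_t=\dim V_t$, $V=V_d$ and $N=N_d$. A curve and its equation share a name. The symbol $O(1)$ denotes a quantity bounded by an absolute constant.

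Let $B_k(X)$ be the space of $k$-element subsets of $X$, and $\pm\mathbb Q$ its sign local system. For a space $X$ over $B_k(\mathbb P^2)$, put $\mathsf H^j(X)=H^j_c(X,\pm\mathbb Q)$. Let $\operatorname{top}X$ be the largest $j$ with $\mathsf H^j(X)\ne0$. If there is none, call $X$ *acyclic* and put $\operatorname{top}X=-\infty$.

One can compute $\mathsf H^*$ by ordering the points and taking the sign-isotypic part. The points may be allowed to coincide, since the coincidence strata have no sign-isotypic cohomology. Hence
$$\mathsf H^*(B_k(X))=\textstyle\bigwedge^kH_c^*(X),\tag{2}$$
in the graded sense: exterior on even classes and symmetric on odd ones. In particular $B_k(\mathbb A^1)$, $B_k(\mathbb P^1)$ and $B_k(\mathbb P^2)$ are acyclic for $k\ge2$, $k\ge3$ and $k\ge4$ respectively.

We freely use the exact sequence of a closed subset, stratifications by semicontinuous invariants, and the Leray spectral sequence with compact supports. For a map $X\to T$, the last gives
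$$\operatorname{top}X\le\dim_{\mathbb R}T+\max_t\operatorname{top}X_t.$$
For varieties, these sequences respect mixed Hodge structures. Moreover, if every $\mathsf H^j(X_t)$ has weights $\le w$, then row $j$ of the Leray sequence has weights $\le w+2\dim T$ [De, Sai].

The next lemma is a standard form of inclusion–exclusion; compare [Va, To, DH].

**Lemma 1.** Let $\rho:S\to X$ be a proper map of varieties, and $\mathcal L$ a local system on $X$ with finite monodromy. Let $B_l(S/X)$ parametrize $l$-element subsets of the fibres, with $B_0(S/X)=X$. There is a spectral sequence of mixed Hodge structures
$$E_1^{l,j}=H_c^j(B_l(S/X),\pm\mathbb Q\otimes\mathcal L)\Rightarrow H_c^{l+j}(X\setminus\rho(S),\mathcal L).$$
Omitting the column $l=0$ gives one converging to $H_c^{l+j-1}(\rho(S),\mathcal L)$.

*Proof.* Cohomological descent [De] gives these sequences with the fibre powers of $S$ in place of $B_l(S/X)$, and without signs. Antisymmetrization is an idempotent commuting with the Čech differential. It is the identity in columns $0$ and $1$, hence on the abutment. Take its image. ∎

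For $Z\in B_k(\mathbb P^2)$, consider the jet map
$$\phi_Z:V\to\bigoplus_{z\in Z}\mathcal O(d)/\mathfrak m_z^2 .$$
Let $L(Z)$ be its kernel and $c(Z)$ its rank. Let $\Lambda(Z)$ be the kernel of its transpose, so that $\dim\Lambda(Z)=3k-c(Z)$. Put
$$Y_k=\{(Z,f):f\in L(Z)\},\qquad \Lambda_k=\{(Z,\lambda):\lambda\in\Lambda(Z)\}.$$
For a locally closed subset $X$, define
$$\mathsf H_i(X)=\mathsf H^{2N-k-i}(X)(N)\ \text{ if }X\subset Y_k,\qquad \mathsf H_i(X)=\mathsf H^{5k-i}(X)(3k)\ \text{ if }X\subset\Lambda_k .$$
We call $i$ the *degree*. We say that a homology group *contains the pair* $(p,q)$ if the Hodge type $(-p,-q)$ occurs in it.

By Lemma 1 and Poincaré duality, the groups $\mathsf H_i(Y_k)$ form the first page of a spectral sequence converging to $H_i(P_d)$. The same holds if $f$ is restricted to any open subset of $V$ containing $P_d$.

Since $H^j_c$ has weights $\le j$, a pair contained in $\mathsf H_i(X)$ satisfies
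$$p+q\ge i+k.\tag{3}$$
Since $P_d$ is smooth, a pair contained in $H_i(P_d)$ satisfies
$$p,q\le i\le p+q.\tag{4}$$
Therefore only the columns $k\le i$ contribute to $H_i(P_d)$.

The following is a form of Fourier duality for linear maps.

**Lemma 2.** If $G\subset B_k(\mathbb P^2)$ is open, $k\ge2$ and $i\ge0$, then $\mathsf H_i(Y_k|_G)\cong\mathsf H_i(\Lambda_k|_G)$.

*Proof.* Let $E\to G$ be the rank $3k$ bundle dual to the target of $\phi$. The space $\{(Z,f,\lambda):\lambda(\phi_Zf)=1\}$ is an affine bundle of rank $3k-1$ over $(G\times V)\setminus Y_k$. It is also an affine bundle of rank $N-1$ over $E\setminus\Lambda_k$. Thus
$$\mathsf H^{2N-k-i+1}((G\times V)\setminus Y_k)(N)\cong\mathsf H^{5k-i+1}(E\setminus\Lambda_k)(3k).$$
Now use that $\mathsf H^j(G\times V)=0$ for $j<2N$ and $\mathsf H^j(E)=0$ for $j<6k$. ∎

## 3. Dependencies lie on curves of low degree

Functions and forms act on functionals by $(\Phi\lambda)(g)=\lambda(\Phi g)$. The next lemma is of Cayley–Bacharach type; compare [EP].

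**Lemma 3.** Let $W\subset\mathbb P^2$ be a finite scheme, and let $\lambda\ne0$ be a functional on $H^0(\mathcal O_W(t))$ vanishing on $V_t$. Suppose that a form $\Phi$ of degree $b$ kills $\lambda$ and that no proper factor of $\Phi$ does. Then
$$\operatorname{length}W\ge b(t-b+3),\qquad \operatorname{length}(W\cap D)\ge(t-b+3)\deg D$$
for each irreducible factor $D$ of $\Phi$.

*Proof.* Put $e=\deg D$, $u=t-b+e$ and $\mu_D=(\Phi/D)\lambda\neq0$. The annihilator of $\mu_D$ defines a subscheme of $W\cap D$ of length $\ell=\dim\mathcal O\mu_D$. Let $I\subset\mathcal O_D$ be its ideal.

Since $\mu_D$ vanishes on $V_u$, we have $H^1(I(u))\ne0$. Serre duality gives a nonzero, hence injective, map $I(u)\to\mathcal O_D(e-3)$. Comparing Euler characteristics gives $\ell\ge e(t-b+3)$.

Now factor $\Phi=D_1\cdots D_n$. Multiplication by $D_{a+1}\cdots D_n$ maps the $a$-th quotient of the chain
$$\mathcal O\lambda\supset D_1\mathcal O\lambda\supset D_1D_2\mathcal O\lambda\supset\cdots$$
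onto $\mathcal O\mu_{D_a}$. Summing over $a$ gives the first inequality. ∎

In particular:

$(*)$ Let $W$ lie on a reduced curve of degree $e$. If $\operatorname{length}(W\cap D)<(t-e+3)\deg D$ for each component $D$, then $W$ imposes independent conditions on $V_t$.

We work in one of two regimes, each with a degree bound $e_0$:

* **(A)** $d\ge4$, $k<3d/2$, and $e_0=2$.
* **(B)** $d$ sufficiently large, $k\le6d$, and $e_0=18$.

Let $0\ne\lambda\in\Lambda(Z)$. The scheme $W$ defined by its annihilator has length at most $2$ at each point $z$, because $\mathcal O\lambda_z$ is spanned by $\lambda_z$ and evaluation at $z$. Choose a form $\Phi$ of least degree $b$ killing $\lambda$. Minimality and Lemma 3 give
$$\tbinom{b+1}2\le2k,\qquad b(d-b+3)\le2k.$$
Hence $b\le2$ in regime (A), and $b\le12$ in regime (B).

Let $C(\lambda)$ be the reduced curve of $\Phi$, and put $C(0)=\emptyset$. By Lemma 3, each component $D$ of $C(\lambda)$ satisfies
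$$|D\cap\operatorname{supp}\lambda|\ge\tfrac12(d-b+3)\deg D>e_0\deg D.\tag{5}$$
By Bézout's theorem, a curve of degree $\le e_0$ contains $\operatorname{supp}\lambda$ if and only if it contains $C(\lambda)$. So $C(\lambda)$ is the unique curve of least degree containing the support.

The condition $\operatorname{supp}\lambda\subset C$ is closed in $\Lambda_k\times\mathbb PV_e$. Therefore $\deg C(\lambda)$ stratifies $\Lambda_k$. Each stratum is the image of this incidence variety under a proper bijection, so we may treat $C(\lambda)$ as a morphism on it.

**Types.** Fix a reduced curve $F$ of degree $\le e_0$, with components $D_\alpha$ of degrees $e_\alpha$. Put $D_\alpha^\circ=D_\alpha\setminus\operatorname{Sing}F$. The *type* $\kappa$ of a finite set $Z\subset F$ consists of $Z\cap\operatorname{Sing}F$ and the numbers $k_\alpha=|Z\cap D_\alpha^\circ|$. The sets of type $\kappa$ form the space
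$$\mathcal B_\kappa=\prod_\alpha B_{k_\alpha}(D_\alpha^\circ).$$

Put $a_\alpha=1$ if $k_\alpha>e_\alpha d/2$, and $a_\alpha=2$ otherwise. Define
$$\sigma:\mathcal B_\kappa\to J,\qquad \sigma(Z)=\mathcal O_F\Big(\sum_\alpha a_\alpha(Z\cap D_\alpha^\circ)\Big),$$
where $J$ is the appropriate component of $\operatorname{Pic}F$. For a subcurve $C\subset F$ and $x\in J$, put
$$\Pi_x(C)=\{(Z,\lambda):Z\in\sigma^{-1}(x),\ \lambda\in\Lambda(Z),\ C(\lambda)=C\}.$$

**Lemma 4.** The number $\rho=\dim\Lambda(Z\cap C)$ is constant on $\sigma^{-1}(x)$. The top degree and the top weight of $\mathsf H^*(\Pi_x(C))$ exceed those of $\mathsf H^*(\sigma^{-1}(x))$ by at most $2\rho$.

*Proof.* Let $R$ be the union of the components of $C$ with $a_\alpha=1$. Put $e=\deg C$ and $e'=\deg R$. By Bézout, $R$ divides every element of $L(Z\cap C)$. So
$$L(Z\cap C)=R\cdot H^0(\mathcal I(d-e')),\qquad \mathcal I=(\mathcal I_{Z\cap C}^2:R).$$
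Let $Z_1$ consist of the points of $Z$ that are smooth points of $C$ and do not lie on $R$. There is an exact sequence
$$0\to\mathcal I_{Z_1}(d-e'-e)\to\mathcal I(d-e')\to\mathcal I\mathcal O_C(d-e')\to0.$$

The set $Z_1$ lies on a curve of degree $e-e'$, and in both regimes
$$|Z_1\cap D_\alpha|\le e_\alpha(d/2+\deg F-e)<e_\alpha(d-2e+3).$$
By $(*)$, the first sheaf has no $H^1$. The third is the tensor product of $\sigma(Z)^{-1}$ with a sheaf depending only on $\kappa$. This proves constancy.

The spaces $\Lambda(Z\cap C)$ therefore form a vector bundle over $\sigma^{-1}(x)$. Its open subset $\Pi_x(C)$ has complement $\bigsqcup_{C'\subsetneq C}\Pi_x(C')$. If $\Pi_x(C)$ is nonempty, the bundles attached to all these $C'$ have rank less than $\rho$. The bounds follow by induction on $C$. ∎

Let $X(F,\kappa,C)\subset\Lambda_k$ be the locus where $Z\cap F$ has type $\kappa$ and $C(\lambda)=C$. With $l=|Z\setminus F|$, we have
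$$X(F,\kappa,C)=B_l(\mathbb P^2\setminus F)\times\bigcup_{x\in J}\Pi_x(C).\tag{6}$$
The first factor has dimension $2l$, so it can only increase the degree $i$ and the sum $p+q$.

**Corollary 5.** If $\deg F\in\{1,2\}$ and each component of $F$ carries at least three points of $Z$, then $X(F,\kappa,C)$ is acyclic.

*Proof.* Here $J$ is a point. The space $\mathcal B_\kappa$ has a factor $B_n(\mathbb P^1)$ with $n\ge3$ or $B_n(\mathbb A^1)$ with $n\ge2$. Apply Lemma 4. ∎

**Proof of Theorem A.** For $i<3d/2$, only columns in regime (A) contribute. By (5) and Corollary 5 with $F=C(\lambda)$, the locus $\lambda\ne0$ in $\Lambda_k$ is acyclic. Lemma 2 gives
$$\mathsf H_i(Y_k)\cong\mathsf H^{5k-i}(B_k(\mathbb P^2))(3k).$$
For $k\le1$ this holds directly, since $Y_k$ is a vector bundle. By (2), these groups together have Poincaré polynomial $(1+t)(1+t^3)(1+t^5)$. Hence $b_i(P_d)\le b_i(GL_3)$ for $i<3d/2$, and (1) finishes the proof. ∎

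From now on we work in regime (B).

## 4. Cancellation in Abel–Jacobi fibres

The next proposition is an analogue, for arbitrary reduced plane curves of bounded degree, of Sawin's square-root cancellation for the Möbius function in short intervals and progressions [Saw]. The proof is different.

**Proposition 6.** For $\deg F\le18$, every type $\kappa$ and every $x\in J$,
$$\operatorname{top}\sigma^{-1}(x)\le\sum_\alpha k_\alpha+O(1).$$

We use the Voronoi decomposition of a flat surface, as in [MS].

**Lemma 7.** Let $\omega\ne0$ be a meromorphic differential on a compact connected Riemann surface, and let $P$ be a finite subset. There are disjoint open sets avoiding $P$, with dense union, each mapped biholomorphically onto a convex subset of $\mathbb C$ by a primitive of $\omega$. Their number is bounded in terms of the genus, $|P|$ and the degree of the polar divisor.

*Proof.* Remove the poles. Then $|\omega|$ is a complete flat metric with cone points. Let $\Sigma$ consist of the zeros of $\omega$, the remaining points of $P$, and one more point. Divide the cone at each $z\in\Sigma$ into closed quadrants $K\subset\mathbb C$. The number of quadrants is bounded as required.

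Let $K_0$ be the set of $v\in K$ such that the segment from $z$ with vector $v$ exists and is a shortest path from its endpoint to $\Sigma$. Equivalently, the branch of the inverse of $\int_z\omega$ determined by $K$ continues to a local isometry from the disc
$$\Delta_v=\{w:|w|^2<2\langle w,v\rangle\}$$
into the complement of $\Sigma$.

For $v,v'\in K_0$, these maps agree on the convex set $\Delta_v\cap\Delta_{v'}$. Also $\Delta_v\cup\Delta_{v'}$ contains $\Delta_{v''}$ for every $v''\in[v,v']$. So $K_0$ is convex.

A shortest path that can be prolonged as a shortest path is the unique one to its endpoint. Hence the interiors of the sets $K_0$ embed disjointly. The images of the $K_0$ cover the surface, and their boundaries have measure zero. ∎

*Proof of Proposition 6.* Let $E\to J$ be the universal cover, a complex vector space of bounded dimension $g$, with $0\mapsto x$. Put $\tilde{\mathcal B}=\mathcal B_\kappa\times_JE$, with projection $\tilde\sigma$ to $E$. Consider
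$$I=\{(\xi,b)\in E^*\times\tilde{\mathcal B}:\operatorname{Re}\xi(\tilde\sigma b)\ge0\}.$$
If $\tilde\sigma b\ne0$, the fibre of $I$ over $b$ is a closed half-space, which has no compactly supported cohomology. If $\tilde\sigma b=0$, the fibre is $E^*$. Thus $\mathsf H^{j+2g}(I)=\mathsf H^j(\sigma^{-1}(x))$. Projecting to $E^*$ gives
$$\operatorname{top}\sigma^{-1}(x)\le\max_\xi\operatorname{top}I_\xi .$$

Fix $\xi$. It defines an invariant differential on $\operatorname{Pic}F$. Its pullback under the Abel map is a section $\omega$ of the dualizing sheaf of $F$, so it has bounded polar degree on each normalized component.

By Lemma 7 there are $A=O(1)$ disjoint open cells in the smooth locus of $F$, with dense union, each identified with a convex set on which $\operatorname{Re}\int\omega$ is affine. On a component where $\omega=0$, use the cells of the differential of a nonconstant ratio of linear forms. The complement of the cells is closed and nowhere dense in a surface, so it has covering dimension at most one.

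Stratify $I_\xi$ by the number of points in each cell. A stratum with at most one point in each cell has covering dimension at most $\sum k_\alpha+A$. It has no cohomology above that degree.

Every other stratum is acyclic. Suppose a cell $\Omega$ contains $n\ge2$ points, and fix the points outside $\Omega$. The Abel map lifts to $E$ on $\Omega$, so the resulting fibre is a disjoint union of sets
$$\Big\{Z\in B_n(\Omega):\sum_{z\in Z}\psi(z)\ge t\Big\},$$
with $\psi$ real affine.

The ordered version of such a set, with coincidences allowed, is $\Omega^n$ minus an open convex subset. If that subset is nonempty, its inclusion induces an isomorphism on $H_c^*$, and the difference has no cohomology. If it is empty, the symmetric group acts trivially on $H_c^*(\Omega^n)$. In both cases the sign part vanishes. ∎

**Lemma 8.** Suppose that in type $\kappa$ each component $D$ of $C$ carries at most $(d-1)\deg D$ points. Then $\mathsf H_i(X(F,\kappa,C))=0$ for
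$$i<2d\deg C+4|Z\cap(F\setminus C)|-O(1).$$

*Proof.* Assume the space is nonempty. Put $e=\deg C$, $n=|Z\cap C|$ and $n'=|Z\cap F|$.

By (5) and $(*)$, vanishing doubly along $C$ at the points of $Z\cap C$ imposes at least $ed-O(1)$ independent conditions on $V$. These conditions vanish on $C\cdot V_{d-e}$. On that subspace, $(*)$ shows that the points impose at least $n-O(1)$ independent conditions. So
$$c(Z\cap C)\ge ed+n-O(1).\tag{7}$$
By (6), Lemma 4 and Proposition 6, a nonzero group has degree
$$i\ge5n'-n'-2(2n-ed)-O(1)=2ed+4(n'-n)-O(1).\qquad∎$$

## 5. Reduction to cubics

Call a space *negligible* if its $\mathsf H_i$ vanishes for $i<8d-O(1)$. Call an irreducible curve $D$ *overfull* for $Z$ if $|Z\cap D|>(d-1)\deg D$. Since $k\le6d$, the overfull curves have total degree at most $6$.

Let $G^e\subset B_k(\mathbb P^2)$ be the set where no curve of degree $\le e$ is overfull, and put $G=G^6$. These sets are open: the defining inequality is a closed condition on arbitrary forms, and any form satisfying it has an overfull factor.

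Let $\mathcal N\subset V$ be the closed set of forms divisible by the square of a form of degree at least $3$. We use the spectral sequence on $V\setminus\mathcal N$. Put
$$Y_k'=\{(Z,f)\in Y_k:f\notin\mathcal N\},\qquad \mathcal N_k=\{(Z,f)\in Y_k|_G:f\in\mathcal N\}.$$

If $f\in L(Z)$, every overfull curve lies in $\operatorname{Sing}f$, by Bézout applied to the partial derivatives. For $f\notin\mathcal N$, the one-dimensional part of $\operatorname{Sing}f$ has degree at most $2$. Fix such an $f$ and stratify the sets $Z\notin G$ by their type on this curve. Every stratum has an acyclic factor, as in Corollary 5.

So the part of $Y'_k$ outside $G$ is acyclic. For $k\ge2$ and $i\ge0$, Lemma 2 gives an exact sequence
$$\mathsf H_{i+1}(\mathcal N_k)\to\mathsf H_i(Y'_k)\to\mathsf H_i(\Lambda_k|_G)\to\mathsf H_i(\mathcal N_k).\tag{8}$$

Let $X(C)\subset\Lambda_k$ be the locus where $C(\lambda)=C$ and no component of $C$ is overfull. Let $X_k$ be the union of the $X(C)$ over all reduced cubics. It is open in the stratum $\deg C(\lambda)=3$.

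**Proposition 9.** For $4\le k\le6d$ and $i<8d-O(1)$, we have $\mathsf H_i(\Lambda_k|_G)\cong\mathsf H_i(X_k)$.

*Proof.* If $\deg C\ne3$, then $X(C)$ is negligible. For $C=\emptyset$ this follows from (2), for degrees $1$ and $2$ from Corollary 5, and for larger degrees from Lemma 8. The curves $C$ vary in families of bounded dimension. So it suffices to show that the part of each $X(C)$ outside $G$ is negligible.

For a reduced curve $R$, let $X(C,R)\subset X(C)$ be the locus where all components of $R$ are overfull. Suppose $R\ne\emptyset$, and stratify by the type on $F=C\cup R$. If $\deg F\le2$, Corollary 5 applies. Otherwise Lemma 8 gives vanishing in degrees below
$$2d\deg C+4d\deg R-O(1)\ge8d-O(1).$$
Thus $X(C,R)$ is negligible.

We prove by induction on $e\le6$ that $X(C,R)|_{G^e}$ is negligible for all $R\ne\emptyset$. We have just treated $e=0$.

Over $G^{e-1}$, every $D\in\mathbb PV_e$ with $|Z\cap D|>e(d-1)$ is irreducible. Marking such a $D$ defines a proper map with at most six points in each fibre, and with image $G^{e-1}\setminus G^e$. Apply Lemma 1 to its pullback to $X(C,R)$, and project column $l$ to the set of marked curves. The fibres are the spaces
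$$X(C,R\cup D_1\cup\dots\cup D_l)|_{G^{e-1}},\qquad 1\le l\le 6,$$
which are negligible by induction.

Hence $X(C,R)|_{G^{e-1}\setminus G^e}$ is negligible for every $R$, including $R=\emptyset$. This completes the induction and the proof. ∎

Split $X_k=X_k^{\rm sm}\sqcup X_k^{\rm sing}$ according to whether the cubic is smooth. Call a pair $(p,q)$ *high* if $\max(p,q)\ge6d-18$. By (4), no high pair occurs in $H_i(P_d)$ for $i<6d-18$. Note also that the pair $\tau$ has $p+q<15d/2$.

## 6. Smooth cubics

**Proposition 10.** For $i<6d-18$, the group $\mathsf H_i(X_k^{\rm sm})$ contains only high pairs. The pair $\tau$ occurs only for $k=m+1+\varepsilon$ and $i=6d-18+\varepsilon$, with the multiplicity stated in Theorem B.

*Proof.* Let $T$ be the space of smooth cubics, and $S_j$ the local system $\operatorname{Sym}^jH^1(C)$ on $T$. We decompose the cohomology of the fibres over $T$ into *terms* $S_j(a)$, and then take cohomology over $T$.

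*Cohomology over $T$.* The Hesse pencil presents $T$ as the quotient of $PGL_3\times Y(3)$ by the Hessian group of order $216$, where $Y(3)$ is the modular curve of level $3$. Therefore
$$H_c^*(T,S_j)=H_c^*(PGL_3)\otimes H_c^*(\mathcal M_{1,1},S_j).$$

By the Eichler–Shimura theorem (see [Zu]), for $j>0$ the second factor lies in degree $1$. Its Hodge types are among $(0,0)$, $(j+1,0)$ and $(0,j+1)$, and $h^{j+1,0}$ is the dimension of the space of cusp forms of weight $j+2$. The same holds after tensoring $S_j$ with the permutation system $\Theta=\mathbb Q[\operatorname{Pic}^0(C)[2]]$. In that case one adds the cusp forms for $\Gamma_0(2)$.

The first factor lies in degrees $\le16$ and has types $(u,u)$ with $u\le8$. The value $u=8$ occurs once, in degree $16$. So a term $S_j(a)$ of degree $i$, with $j>0$, contributes only in degrees $\ge i-17$. It contributes only the pairs
$$(a-u,\ a-u),\qquad(a-u-j-1,\ a-u),\qquad(a-u,\ a-u-j-1).\tag{9}$$

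*Ranks.* Let $Z\subset C$ have $n\le3d-3$ points. There is an exact sequence
$$0\to H^0(\mathcal I_Z(d-3))\to L(Z)\to H^0(\mathcal O_C(d)(-2Z)),$$
whose last map is onto for $n<3d-9$. Writing $H$ for the class of a line, we obtain:

* If $n\le3d/2$, then $\Lambda(Z)=0$, unless $2Z\sim dH$. In that case $c=3d+n-1$.
* If $3d/2<n\le3d-9$, then $c=3d+n$, unless $Z\sim(d-3)H$. In that case $c=3d+n-1$.
* If $n>3d-9$, then $c=6d-9$.

Every nonzero $\lambda\in\Lambda(Z)$ has $C(\lambda)=C$.

*Terms.* By (2), a vector bundle of rank $3n-c$ over $B_n(C)$ has the following terms.

| degree | terms |
|---|---|
| $2c-2n-1$ | $S_{n-1}(c-1)$ |
| $2c-2n$ | $S_n(c)$ and $S_{n-2}(c-1)$ |
| $2c-2n+1$ | $S_{n-1}(c)$ |

Over a single linear equivalence class, such a bundle has only the term $S_{n-1}(c)$, in degree $2c-2n+1$. To see this, note that the ordered version of the class is a translate of $K=\ker(E^n\to E)$, where $E=\operatorname{Pic}^0C$. Since $H^1(K)=H^1(E)\otimes\mathrm{std}$, the sign part of $H^{n-1}(K)$ contains $S_{n-1}$, which has dimension $n$. The sign part of $H^*(E^n)=H^*(E)\otimes H^*(K)$ has dimension $4n$, so there is nothing else.

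For $n=3d/2$, the relevant classes form a copy of $\operatorname{Pic}^0(C)[2]$. So the term is tensored with $\Theta$.

Two operations produce all remaining terms.

* Removing the zero section of a bundle of rank $\rho\ge1$ adds copies of its terms, with $a$ raised by $\rho$ and the degree raised by $2\rho-1$.
* Adding points off $C$ tensors the terms with the exterior algebra on $\mathbb Q(1)$ in degree $1$ and $S_1(3)$ in degree $3$. This is (2) for $\mathbb P^2\setminus C$.

We have $S_j(a)\otimes S_1(3)=S_{j+1}(a+3)\oplus S_{j-1}(a+2)$. So each new term has larger degree, larger $a$, and larger *excess* $a-j-3d$. If $j$ changes, the excess grows by at least $2$. In all terms $j\ge n-3>0$.

*Low degrees.* If $n\le3d-9$, all terms have degree $\ge6d-1$. This includes the term created by deleting the special class when $n=3d-9$, which has degree $6d$. These terms contribute in degrees $\ge6d-18$.

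If $c=6d-9$, then $a\ge6d-10$ in every term, so all the pairs (9) are high. This covers $n>3d-9$ and proves the first assertion.

*The pair $\tau$.* By (9), it arises only from a term with $j=m$ and
$$\text{excess}+(8-u)=\varepsilon .$$
Such a term has $n\le m+3$. Before the two operations, the terms with such $n$ are:

* excess $0$: $S_{n-1}(3d+n-1)$ for $n\ge3d/2$, and $S_n(3d+n)$ for $n>3d/2$;
* excess $1$: $S_{n-2}(3d+n-1)$ and $S_{n-1}(3d+n)$, for $n>3d/2$.

If $\varepsilon=0$, then $m\le3d/2\le m+1$. The only possibility is $S_{n-1}(3d+n-1)$ with $n=m+1$, in degree $6d-1$. It carries the factor $\Theta$ exactly when $d\equiv2\pmod4$.

If $\varepsilon=1$, then $n\ge m+2$. The only possibility is $S_{n-2}(3d+n-1)$ with $n=m+2$, in degree $6d$.

In both cases $u=8$ and $k=n$. Since $\tau$ occurs in just one place, it cannot cancel in any of the sequences used. ∎

## 7. Singular cubics

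**Proposition 11.** For $i<6d-18$, the group $\mathsf H_i(X_k^{\rm sing})$ contains only high pairs. The pair $\tau$ occurs in no degree.

*Proof.* There are six projective orbits of singular reduced cubics. Fix such a cubic and take $F=C$. By (6), we may assume $Z\subset C$; put $n=|Z|$. The Abel map identifies each $D_\alpha^\circ$ with a component of $\operatorname{Pic}C$.

Suppose $C$ is cuspidal, a conic with a tangent line, or three concurrent lines. Then $J\cong\mathbb A^1$, and the ordered fibres of $\sigma$ are affine spaces. So the fibres are acyclic, and $X(C)$ is acyclic by Lemma 4.

Otherwise $C$ is a cycle of $r\le3$ rational curves with $r$ nodes, its orbit has dimension $9-r$, and $J\cong\mathbb G_m$. Fix a type, and put $k^\circ=\sum k_\alpha$ and $s=n-k^\circ\le r$.

An ordered fibre of $\sigma$ consists of one or two cosets $K$ of a codimension one subtorus of $\mathbb G_m^{k^\circ}$. Each coset is stable under the permutations, and equivariantly
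$$H_c^*(\mathbb G_m^{k^\circ})=H_c^*(K)\otimes H_c^*(\mathbb G_m).$$
By (2), $\mathsf H^*(\sigma^{-1}(x))$ therefore has degrees $\le k^\circ+r-2$ and weights $\le2r-2$.

Apply Lemma 4, and let $x$ and $C$ vary. A stratum on which $c(Z)=c$ contributes only pairs with
$$p+q\ge2c-(2r-2)-2-2(9-r)=2c-18.\tag{10}$$
By (5) and (7), $c\ge9d/2-O(1)$. So $\tau$ does not occur.

For the first assertion, let $x_0=\mathcal O_C(d-e')$, where $e'$ is the total degree of the components with $a_\alpha=1$. Put $\theta=1$ if $\sigma(Z)=x_0$, and $\theta=0$ otherwise. Let $Z^\circ=Z\setminus\operatorname{Sing}C$, and put
$$\mathcal M=\mathcal O_C(d-3)(-Z^\circ),\qquad\beta=h^0(\mathcal M),\qquad\delta=h^1(\mathcal M)=h^0(\mathcal M^{-1}).$$
Let $\eta$ be the dimension of the image of $L(Z)$ in $H^0(\mathcal O_C(d))$. The kernel of this restriction is $C\cdot H^0(\mathcal I_{Z^\circ}(d-3))$, so
$$c=3d+k^\circ-\delta-\eta=6d-9-\beta-\eta.\tag{11}$$

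**Step 1: if some $\lambda\in\Lambda(Z)$ has $C(\lambda)=C$, then $\eta\le\theta$.**

A minimal factor of $C^2$ killing $\lambda$ has the form $CR$ with $R\subset C$. For a component $D$ of $R$, the nonzero functional $(CR/D)\lambda$ is a combination of evaluations at points of $Z\cap D$. Lemma 3 gives $|Z\cap D|\ge(d-3)\deg D$. Hence every $f\in L(Z)$ has the form $Rg$, and $g|_C$ is a section of
$$\mathcal F=(\mathcal I_Z^2:R)\mathcal O_C(d-\deg R).$$

By Serre duality, $R\lambda$ defines a map $\mathcal F\to\omega_C=\mathcal O_C$. No proper subcurve of $C$ kills $R\lambda$, so this map is nonzero on every component, and hence injective. Thus $\eta\le1$, and $\eta=1$ forces $\mathcal F\cong\mathcal O_C$.

In that case the ideal defining $\mathcal F$ is trivial at the nodes, where neither $\mathfrak m$ nor $\mathfrak m^2$ is principal. So
$$\mathcal O_C(d-\deg R)\cong\mathcal O_C\big(2(Z^\circ\setminus R)+(Z^\circ\cap R)\big).$$
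Comparing degrees shows that $R$ is the union of the components with $a_\alpha=1$. Hence $\theta=1$.

**Step 2: the estimate.**

Call $Z$ *saturated* if some conic $Q\subset C$ contains at least $2d-3$ points of $Z$ in its own smooth locus. In this step we treat the types which are unsaturated, or for which $\mathcal M$ has degree $\le0$ on every component. Stratify $J$ by $c$ and $\theta$.

Suppose $\beta=0$. Then $k_\alpha>e_\alpha d/2$ for all $\alpha$, since otherwise $\mathcal M$ would have large degree on a component. So $\eta=0$ and $c=6d-9$. By (10), all resulting pairs are high.

Suppose $\beta>0$. We claim that
$$2\delta+2\eta\le2\theta+r-s.\tag{12}$$
If $\delta=0$, this follows from Step 1. If $\mathcal M$ is trivial, then $\delta=\theta=1$ and $\eta=0$.

In the remaining case, $\mathcal M$ is nontrivial and both $\mathcal M$ and $\mathcal M^{-1}$ have nonzero sections. Then $\mathcal M$ has positive degree on some component, so $Z$ is unsaturated. All products of sections of $\mathcal M$ and $\mathcal M^{-1}$ vanish. Hence the support $Q$ of a general section of $\mathcal M^{-1}$ is a line or a conic, meeting the rest of $C$ in two nodes. Let $s_Q$ be the number of these two nodes that lie in $Z$.

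Riemann–Roch on $Q$, applied to the sections vanishing at these two nodes, gives
$$\delta=|Z^\circ\cap Q|-(d-3)\deg Q-1.$$
No line of $C$ is overfull and $Z$ is unsaturated, so
$$|Z^\circ\cap Q|+s_Q\le(d-3)\deg Q+2.$$
Therefore $\delta=1$ and $s_Q=0$, and so $r-s\ge2$. With Step 1, this proves (12).

By Lemma 4, (11) and (12), these strata of $X(C)$ have cohomology only in degrees
$$\begin{aligned}i&\ge5n-(k^\circ+r-2)-2(3n-c)-2(1-\theta)\\&=6d-2\delta-2\eta+2\theta-s-r\ \ge\ 6d-2r.\end{aligned}$$
Letting $C$ vary in its orbit lowers this bound by $2(9-r)$, to $6d-18$.

**Step 3: the remaining types cancel.**

Here $C$ is reducible. Before stratifying by type, stratify by $\nu=\max_Q|Z\cap Q|$, where $Q$ runs over the conics in $C$. The number $n-\nu$ is the least $k_\alpha$ among the lines of $C$.

If $\nu\le2d-4$, then $Z$ is unsaturated. If $\nu\ge2d-3$ and $n-\nu\ge d-3$, then $\mathcal M$ has degree $\le0$ on every component. Step 2 covers both cases.

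Suppose $\nu\ge2d-3$ and $n-\nu\le d-4$. The conic $Q$ attaining $\nu$ is unique. Indeed, in a triangle, both lines of such a conic have $k_\alpha\ge(2d-3)-(d-1)-1=d-3$. The residual line $D$ is automatically not overfull.

If $Q$ is a pair of lines, subdivide by the numbers of points on the two lines and by whether the node of $Q$ lies in $Z$. Each resulting piece is either wholly unsaturated, and covered by Step 2, or wholly saturated. A saturated piece has the form
$$B_\nu(\mathbb P^1)\times B_{n-\nu}(D^\circ)\quad\text{or}\quad B_{n_1}(\mathbb A^1)\times B_{n_2}(\mathbb A^1)\times B_{n-\nu}(D^\circ),$$
where $n_1=d-1$ and $n_2\ge d-2$.

On such a piece, Bézout gives $L(Z\cap Q)=Q^2V_{d-4}$. So the dimensions of $\Lambda(Z)$ and $\Lambda(Z\cap Q)$ do not depend on $Z\cap Q$. Consequently the locus $\lambda\in\Lambda(Z)\setminus\Lambda(Z\cap Q)$ is acyclic.

This locus contains the locus $C(\lambda)=C$ as an open subset. On the complement, $C(\lambda)$ contains $D$ and omits a component of $Q$. Each omitted component $D_\alpha$ carries at least $e_\alpha(d-2)$ points, so the complement is negligible by Lemma 8. Hence the saturated piece of $X(C)$ is negligible. ∎

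## 8. Nonreduced forms and the end of the proof

**Proposition 12.** For $k\le6d$ and $i\le6d$, the group $\mathsf H_i(\mathcal N_k)$ contains only high pairs. The pair $\tau$ occurs in no degree.

*Proof.* By (3), negligible strata affect neither assertion. The stratum $f=0$ is negligible. Otherwise write $f=h^2g$ with $g$ squarefree, and stratify by $e=\deg h\ge3$.

The forms with $e\ge7$ have codimension at least $14d-O(1)$, and the fibres of $\mathcal N_k$ over them have dimension $\le k$. They contribute only in degrees $\ge28d-3k-O(1)$, so they are negligible.

Let $3\le e\le6$. Fix $h$, let $F$ be its reduced curve, and fix the type $\kappa$ of $Z\cap F$. The condition $Z\in G$ depends only on $\kappa$, because every overfull curve is a component of $F$. Put $n=|Z\cap F|\le d\deg F$, $l=k-n$ and $t=d-2e$. The stratum is $\mathcal B_\kappa\times W$, where $W$ parametrizes squarefree forms $g\in V_t$ with $l$ marked singular points off $F$.

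The singular points of a reduced curve of degree $t$ impose independent conditions on $V_t$. Indeed, the conductor ideal twisted by $\mathcal O(t)$ is the pushforward of $K\otimes\mathcal O(3)$ from the normalization, so it has no $H^1$. The map $W\to V_t$ has finite fibres, and the tangent vectors to its image at a general point vanish at the marked points. Hence $\dim W\le N_t-l$.

By (2), $\operatorname{top}\mathcal B_\kappa\le n+O(1)$. So the stratum contributes only in degrees
$$i\ge4ed-2n+l-O(1).\tag{13}$$
It is negligible unless $h$ is a reduced cubic. In that case (3) and (13) give $p+q\ge9d-O(1)$, which excludes $\tau$.

Suppose $h$ is a singular reduced cubic with $r$ components. Then $\mathsf H^*(\mathcal B_\kappa)$ has weights $\le2r$, and the orbit of $h$ has dimension $\le9-r$. Since $N-N_{d-6}=6d-9$, every pair has $p+q\ge12d-36$ and is high.

Suppose $h$ is smooth. By (13), only $l=O(1)$ matters for $i\le6d$. Dropping the requirement that $g$ be squarefree adds a negligible locus, of codimension at least $2d-O(1)$. It turns $W$ into a vector bundle of rank $N_{d-6}-3l$ over $B_l(\mathbb P^2\setminus F)$. The terms are now those of Section 6 with $c=6d-9$, and $n\ge 3d-O(1)$ by (13). So all pairs are high. ∎

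**Proof of Theorem B.** We use the spectral sequence with first page $\mathsf H_i(Y'_k)$. For $k\le3$, the space $Y_k$ is a vector bundle and $Y_k\setminus Y_k'$ is negligible. In degrees below $8d-O(1)$, these columns therefore have total Poincaré polynomial $(1+t)(1+t^3)(1+t^5)$ and are of Tate type.

(1) Let $i<6d-18$. By (3) and (4), a pair in $H_i(P_d)$ is not high and comes from a column $k\le i$. By (8) and Propositions 9–12, the columns $4\le k\le6d$ contain only high pairs in degree $i$. Hence $b_i(P_d)\le b_i(GL_3)$, and the decomposition (1) gives the assertion.

(2) Write $\tau=(p,q)$. By (4), it can occur in $H_i(P_d)$ only for $i\ge q$. Differentials change the degree by one, so it suffices to examine the first page in degrees $i\ge q-1$.

By (3), an occurrence of $\tau$ there has $k\le p+1\le6d$ and $i<15d/2$. By (8) and Propositions 9–12, exactly one group in this region contains $\tau$. It has $k=m+1+\varepsilon$ and $i=6d-18+\varepsilon$, and it contains $\tau$ with the stated multiplicity. No differential can affect this part, so it survives. The multiplicity is positive because the even weight $m+2$ is at least $16$. ∎
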